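\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{\bf Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\V}{\mathcal V}
\newcommand{\nn}{\mathbf n}
\newcommand{\ee}{\mathrm e}
\newcommand{\f}{\varphi}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cn}{cn}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title[A short proof of the local Birkhoff Conjecture]{A short proof of the local Birkhoff Conjecture for convex billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

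\begin{document}

\begin{abstract}
A theorem of Kaloshin and Sorrentino states that a rationally integrable billiard table close to an ellipse is itself an ellipse. We give a short, self-contained proof, valid for every eccentricity and with $C^7$ in place of $C^{39}$ regularity. The dynamics enters through one telescoping identity. The linearized problem is solved on the complexified ellipse: long periodic orbits extend a solution to the complement of two slits, triangles carry it across the slits, and pentagons leave it with at most four simple poles.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^2$ be a bounded, strictly convex domain with smooth boundary. A \emph{billiard trajectory} in $\Omega$ is a polygonal line with vertices on $\partial\Omega$, any two consecutive sides of which make equal angles with the boundary. Recording the position and the angle at each vertex gives the \emph{billiard map}, an area-preserving twist map of the annulus $\partial\Omega\times(0,\pi)$; see \cite{Tab} for background. A \emph{caustic} is a curve in $\Omega$ whose tangent lines are reflected into tangent lines. Each convex caustic yields a non-contractible invariant curve in the annulus, and so has a rotation number.

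\subsection{Integrable billiards and Birkhoff conjecture}
In an elliptic table every smaller confocal ellipse is a caustic. The conjecture attributed to Birkhoff, which appeared in print in \cite{Po}, says that no other convex table is integrable. Its content depends on the meaning given to integrability. We use the following one, from \cite{ADK,KS}.

\begin{definition}\label{def:int}
A caustic is an \emph{integrable rational caustic} if all points of its invariant curve are periodic. A domain is \emph{rationally integrable} if it has such a caustic of rotation number $1/q$ for each $q\ge3$.
\end{definition}

Avila, De Simoi and Kaloshin \cite{ADK} showed that the only rationally integrable domains near an ellipse of small eccentricity are ellipses. Kaloshin and Sorrentino \cite{KS} removed the restriction on the eccentricity, and theirs is the theorem that we reprove.

Other known results have different hypotheses. Bialy \cite{Bi} treats foliations of the whole annulus, and Bialy and Mironov \cite{BM22} treat centrally symmetric tables. Huang, Kaloshin and Sorrentino \cite{HKS} and Koval \cite{Ko} use only caustics near the boundary, but need rotation numbers $p/q$ with $p>1$ and restrict the eccentricity. Huang \cite{Hu} proves local rigidity of non-circular ellipses from the rational caustics in any open interval of rotation numbers. The preprint \cite{OAI} presents a non-perturbative proof of the conjecture for $C^\infty$ tables in which caustics foliate a full neighborhood of the boundary. Definition \ref{def:int} provides neither an interval of rotation numbers nor a foliation.

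Fix an ellipse $\E_0$ and a regular analytic parametrization $\gamma_0$ of it. We call $\partial\Omega$ \emph{$C^r$-$M$-close and $C^1$-$\varepsilon$-close} to $\E_0$ if it has a parametrization $\gamma$ with $\|\gamma-\gamma_0\|_{C^r}\le M$ and $\|\gamma-\gamma_0\|_{C^1}\le\varepsilon$. Up to a change of constants, this covers graphs over $\E_0$ in elliptic coordinates, as in \cite{KS}, and in normal coordinates, as in \cite{ADK}.

\begin{maintheorem}[{\bf Local Birkhoff Conjecture}]
Let $\E_0$ be an ellipse of any eccentricity $e_0\in[0,1)$, let $r\ge7$ and let $M>0$. There is $\varepsilon=\varepsilon(\E_0,M)>0$ such that every rationally integrable $C^r$ domain whose boundary is $C^r$-$M$-close and $C^1$-$\varepsilon$-close to $\E_0$ is an ellipse.
\end{maintheorem}

The case $r\ge39$ is the Main Theorem of \cite{KS}. When $e_0>0$, our proof needs only the caustics with $q=3$ and $q\ge q_0$, for an arbitrary $q_0$; see Remark \ref{rem:fewer}.

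\subsection{Relation to earlier proofs}
The argument of \cite{KS} takes from \cite{ADK} an estimate for the perimeters of perturbed periodic orbits. Its core is the claim that certain \emph{dynamical modes}, together with five infinitesimal motions of the ellipse, form a basis of $L^2$. This involves inverting infinite correlation matrices and comparing strips of analyticity. An approximation scheme in varying elliptic coordinates then concludes.

None of these ingredients is used below. An exact identity, \eqref{eq:exact}, replaces the perimeter estimate. The approximating ellipse is obtained once, by truncating a Fourier series. Instead of constructing a basis, we solve the linearized equations directly. The main new observation is that for $q=3$ the linearized equation has three terms, only one of which can lie inside a slit at a time, so that the other two continue it analytically (Lemma \ref{lem:triangles}). Beyond textbook analysis, we quote only classical properties of Jacobi's functions and of the rotation number in an ellipse.

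Several ideas are borrowed.
\begin{itemize}
\item The plan of linearizing at a well-chosen ellipse, comparing the dynamical modes with Fourier modes in Lazutkin's angle, and absorbing errors by interpolation is that of \cite{ADK,KS}.
\item The linearized equations are due to Ram\'irez-Ros \cite{RR} and to Pinto-de-Carvalho and Ram\'irez-Ros \cite{PR}. They are studied through complex singularities in \cite{PR,DCR,KS}.
\item The description of reflections by the support function comes from Bialy and Mironov \cite{BM17}. Bialy and Tabachnikov \cite{BT} derive from it telescoping identities akin to \eqref{eq:exact}, and a form of Lemma \ref{lem:angle}.
\item Closest to Section \ref{sec:linear} is the work of Huang \cite{Hu}. Starting from an interval of rotation numbers, he also shows that solutions are rational with at most four simple poles. His continuation uses a Borel--Volterra equation, Picard--Fuchs identities and an analysis of monodromy, none of which is needed here. He bounds the order of the poles by pairing singular points one step apart and varying the caustic; Lemma \ref{lem:pentagons} is a two-caustic version of that argument.
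\item That high-frequency conditions force analyticity appears in \cite{Hu,OAI}. We need the exact domain and a growth bound, and get both by a device modeled on the classical area theorem for univalent functions.
\end{itemize}

\subsection{Organization of the article}
Sections \ref{sec:setting} and \ref{sec:angle} collect formulae for support functions and elliptic billiards, and Section \ref{sec:outline} outlines the proof. Its three ingredients occupy Sections \ref{sec:preservation}--\ref{sec:linear} and are combined in Section \ref{sec:proof}.

\section{Notation and setting}\label{sec:setting}

Put $\nn(\psi)=(\cos\psi,\sin\psi)$. If $\partial\Omega$ has positive curvature and $H(\psi)=\max_{P\in\partial\Omega}P\cdot\nn(\psi)$ is its support function, the boundary point with outer normal $\nn(\psi)$ is $P(\psi)=H\nn+H'\nn'$.

A \emph{billiard $q$-gon}, $q\ge3$, is an orbit of period $q$ and rotation number $1/q$. Its vertices $P(\psi_j)$ are cyclically ordered, with $\psi_{j+q}=\psi_j+2\pi$, so it is a convex polygon. Its exterior angles are twice the angles $\alpha_j$ between its sides and the boundary. Hence $0<\alpha_j<\pi/2$ and $\sum_{j=0}^{q-1}\alpha_j=\pi$. The side leaving $P(\psi_j)$ (upper sign) and the side arriving there (lower sign) lie on the lines $\{z:z\cdot\nn(\xi)=p\}$ with
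\begin{equation}\label{eq:sides}
\xi=\psi_j\pm\alpha_j,\qquad p=H(\psi_j)\cos\alpha_j\pm H'(\psi_j)\sin\alpha_j .
\end{equation}
In particular $\psi_j+\alpha_j=\psi_{j+1}-\alpha_{j+1}$. A non-contractible curve in the annulus projects onto $\partial\Omega$. Therefore an integrable rational caustic of rotation number $1/q$ gives the following property, which is all that we use:
\begin{equation}\tag{$R_q$}
\text{every point of $\partial\Omega$ is a vertex of a billiard $q$-gon.}
\end{equation}

For $a\ge b>0$, let $\E_{a,b}$ be the ellipse $\f\mapsto(b\cos\f,a\sin\f)$. Its eccentricity is $e=\sqrt{1-b^2/a^2}$ and its support function is
\[
h(\psi)=\sqrt{a^2\sin^2\psi+b^2\cos^2\psi}.
\]
The parameter $\f$ and the normal angle $\psi$ are related by
\begin{equation}\label{eq:phi}
\sin\f=\frac{a\sin\psi}{h},\quad \cos\f=\frac{b\cos\psi}{h},\quad
\frac{d\f}{d\psi}=\frac{ab}{h^2},\quad 1-e^2\sin^2\f=\frac{b^2}{h^2}.
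\end{equation}
The function $h^2$ is the value at $\nn$ of a quadratic form of determinant $a^2b^2$. In the basis $\nn,\nn'$ the first row of its matrix is $(h^2,hh')$, so the last entry is $h'^2+a^2b^2/h^2$. Thus, with $h,h'$ evaluated at $\psi$ on the right,
\begin{equation}\label{eq:quadratic}
h(\psi\pm\alpha)^2=(h\cos\alpha\pm h'\sin\alpha)^2+a^2b^2\,\frac{\sin^2\alpha}{h^2}.
\end{equation}

Constants $C$, and those implied by $O(\cdot)$, never depend on $q$. Except in Section \ref{sec:linear}, where the ellipse is fixed, they are uniform for $(a,b)$ in compact subsets of $\{a\ge b>0\}$.

\section{Action-angle coordinates in an ellipse}\label{sec:angle}

\subsection{Jacobi elliptic functions}\label{sec:jacobi}
For $0\le k<1$ let
\[
F(\f;k)=\int_0^\f\frac{ds}{\sqrt{1-k^2\sin^2s}},\qquad K=K(k)=F(\pi/2;k),
\]
and set $\sn t=\sin\f$, $\cn t=\cos\f$ when $t=F(\f;k)$.

Let $X$ be the conic $\{(x,y)\in\C^2:x^2+y^2=1\}$ together with its two points at infinity. It is a Riemann sphere with coordinate $y+ix$, and we give it the spherical metric. We identify $\E_{a,b}$ with the real circle $(x,y)=(\sin\f,\cos\f)$. For $0<k<1$, the set
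\[
\Sigma_k=\{x\in\R\cup\{\infty\},\ |x|\ge1/k\}\subset X
\]
consists of two disjoint arcs, the \emph{slits}, which end at the four points where $x=\pm1/k$. Put $K'=K(\sqrt{1-k^2})$ and $\Lambda=2K\Z+2iK'\Z$. The map $\Pi_k=(\sn,\cn)$ extends to a holomorphic map $\C\to X$ with the following classical properties \cite{Akh}.
\begin{itemize}
\item[(E1)] Translations by $2K$ and $2iK'$ change $(x,y)$ into $(-x,-y)$ and $(x,-y)$, respectively. The induced map $\C/2\Lambda\to X$ has degree two, and $t\mapsto2K+2iK'-t$ exchanges its sheets. So $\Pi_k$ is even about each point of $K+iK'+\Lambda$ and locally biholomorphic elsewhere.
\item[(E2)] $\Pi_k^{-1}(\Sigma_k)=\{t:\im t\in K'+2K'\Z\}$. With (E1), this shows that $\Pi_k$ maps the cylinder $\{|\im t|<K'\}/4K\Z$ biholomorphically onto $X\setminus\Sigma_k$.
\item[(E3)] With $R_k(x)=(1-x^2)(1-k^2x^2)$,
\[
(\sn' t)^2=R_k(\sn t),\quad \sn(t+iK')=\frac1{k\sn t},\quad
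\sn^2(K-t)=\frac{1-\sn^2t}{1-k^2\sn^2t}.
\]
\end{itemize}

\subsection{Dynamics on a caustic}
For $0\le J<1/a$ define
\[
\delta_J=\arcsin(Jh),\quad p_J=\sqrt{h^2-a^2b^2J^2},\quad
k_J^2=\frac{e^2}{1-b^2J^2},\quad \theta_J=\frac{\pi F(\f;k_J)}{2K(k_J)} .
\]
Here $J$ is Joachimsthal's integral, $p_J$ is the support function of a confocal caustic, and $\delta_J$ is the angle at which its tangents meet $\E_{a,b}$. The rotation number of this caustic is
\[
\omega(J)=\frac{F(\arcsin aJ;k_J)}{2K(k_J)},
\]
and it increases strictly from $0$ to $1/2$ as $J$ runs through $[0,1/a)$; see \cite{CF,PR}, where the caustic parameter is $\lambda=abJ$. We view $\theta_J$ as a function of $\psi$. By \eqref{eq:phi},
\begin{equation}\label{eq:dtheta}
\frac{d\theta_J}{d\psi}=\frac{\kappa_J}{h\cos\delta_J},\qquad
\kappa_J=\frac{\pi a\sqrt{1-b^2J^2}}{2K(k_J)} .
\end{equation}
The billiard acts on $\theta_J$ as a rotation. We need this fact in the following form.

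\begin{lemma}\label{lem:angle}
Let $\Theta_J(\xi)=\kappa_J\int_0^\xi ds/p_J(s)$. Then
$\Theta_J(\psi\pm\delta_J(\psi))=\theta_J(\psi)\pm\pi\omega(J)$.
\end{lemma}

\begin{proof}
By \eqref{eq:quadratic}, the function $h\cos\delta_J\pm h'\sin\delta_J$ has square $p_J(\psi\pm\delta_J)^2>0$. It is positive at $\psi=0$, hence everywhere. Since $\delta_J'=(h'/h)\tan\delta_J$, we get
\[
p_J(\psi\pm\delta_J)=(1\pm\delta_J')\,h\cos\delta_J .
\]
So both differences $\Theta_J(\psi\pm\delta_J)-\theta_J$ are constant, by \eqref{eq:dtheta}. The two constants are opposite, because $\Theta_J,\theta_J$ are odd and $\delta_J$ is even. Finally, choose $\psi\in[0,\pi/2)$ with $\psi=\delta_J(\psi)$. There $\Theta_J(\psi-\delta_J)=0$, while $\sin\f=aJ$ and so $\theta_J=\pi\omega(J)$.
\end{proof}

For $q\ge3$ define $J_q$ by $\omega(J_q)=1/q$, and abbreviate the subscript $J_q$ to $q$. By strict monotonicity, $J_q$ depends continuously on $(a,b)$. It satisfies
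\begin{equation}\label{eq:Jq}
aJ_q=\sn\big(2K(k_q)/q\big)\qquad(\text{modulus }k_q).
\end{equation}
Since $aJ_q\le aJ_3<1$ and $k_q\le k_3<1$, the quantities $\kappa_q$, $p_q$ and $\cos\delta_q$ lie between two positive constants, and
\begin{equation}\label{eq:asymp}
C^{-1}\le qJ_q\le C,\qquad 0\le k_q^2-e^2\le Cq^{-2}.
\end{equation}
The angle $\theta_J$ for $J=0$ is \emph{Lazutkin's angle}; we denote it simply by $\theta$. As $F$ is smooth in $(\f,k^2)$, the changes of variable between $\psi$, $\theta$ and $\theta_q$ have uniformly bounded derivatives of each order, and $\|\theta_q-\theta\|_{C^2}\le Cq^{-2}$.

\subsection{Dynamical modes}
Let $f$ be a function or a distribution on the circle. We always reserve the hat for Fourier coefficients in Lazutkin's angle:
\[
\hat f(j)=\frac1{2\pi}\int f\,\ee^{-ij\theta}\,d\theta,\qquad
\|f\|_*=\sup_{j\in\Z}|\hat f(j)| .
\]
Recall that $\sum_j|\hat g(j)|\le C\|g\|_{C^1}$. For $|q|\ge3$, with the convention $\theta_{-q}=\theta_q$, put
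\[
L_q(f)=\frac1{2\pi}\int f\,\ee^{-iq\theta_q}\,d\theta_q=\sum_jA_{qj}\hat f(j),
\qquad A_{qj}=L_q(\ee^{ij\theta}).
\]

\begin{lemma}\label{lem:modes}
We have $A_{q0}=0$ and $|A_{qq}-1|+\sum_{j\ne q}|A_{qj}|\le C/|q|$.
\end{lemma}

\begin{proof}
Clearly $L_q(1)=0$. Moreover $A_{qj}=\hat g_q(q-j)$, where $g_q=\ee^{-iq(\theta_q-\theta)}\,d\theta_q/d\theta$, and $\|g_q-1\|_{C^1}\le C/|q|$.
\end{proof}

\begin{definition}
We call $f$ \emph{$q$-balanced} if $\int f\,\ee^{-ilq\theta_q}\,d\theta_q=0$ for all integers $l\ne0$. Equivalently, the $q$ translates of $f$ by multiples of $2\pi/q$ in the variable $\theta_q$ have a constant sum.
\end{definition}

\section{Outline of the proof}\label{sec:outline}

We measure the deviation of $\Omega$ from an ellipse by $u=H^2-h^2$. For a circle all the angles $\theta_q$ equal $\psi$. A function that is $q$-balanced for every $q\ge3$ is then a trigonometric polynomial of degree at most two, and its five coefficients match the five parameters of an ellipse. The general case follows this pattern.

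\smallskip
\noindent\textbf{Step 1} (\emph{Linearization}). Property $(R_q)$ makes $u$ $q$-balanced up to a quadratic error (Proposition \ref{prop:preservation}).

\smallskip
\noindent\textbf{Step 2} (\emph{Elliptic motions}). The ellipse can be chosen so that $u$ satisfies five linear conditions, which exclude all non-zero infinitesimal motions within the family of ellipses (Lemmas \ref{lem:transverse} and \ref{lem:normalize}).

\smallskip
\noindent\textbf{Step 3} (\emph{Linear rigidity}). These motions are the only solutions of the linearized equations (Proposition \ref{prop:linear}).

\smallskip
\noindent\textbf{Step 4} (\emph{Compactness}). Along a sequence of counterexamples, $u/\|u\|_*$ would have a non-zero limit, which Steps 1--3 rule out.

\section{Preservation of rational caustics}\label{sec:preservation}

\begin{proposition}\label{prop:preservation}
Let $\partial\Omega$ be a $C^3$ curve of positive curvature with support function $H\ge b/2$, and assume that $u=H^2-h^2$ satisfies $\|u\|_{C^1}\le1$. If $(R_q)$ holds, then
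\[
\Big|\int u\,\ee^{-ilq\theta_q}\,d\theta_q\Big|\le Cq\,\|u\|_{C^1}\|u\|_{C^2}
\qquad\text{for all integers }l\ne0 .
\]
\end{proposition}

\begin{proof}
Put $\eta=\|u\|_{C^1}$. Take any $\psi_0$ and a billiard $q$-gon $(\psi_j,\alpha_j)$ of $\Omega$ starting there. Set $Y_j=\sin\alpha_j/h(\psi_j)$. All sums below run over one period.

\smallskip
\emph{An exact identity.} Let $I_j$ be the value of $h(\xi)^2-p^2$ on the side from $P(\psi_j)$ to $P(\psi_{j+1})$. By \eqref{eq:sides} and \eqref{eq:quadratic},
\begin{align*}
I_j&=a^2b^2Y_j^2-B_j-\tfrac12u'(\psi_j)\sin2\alpha_j,\\
I_{j-1}&=a^2b^2Y_j^2-B_j+\tfrac12u'(\psi_j)\sin2\alpha_j,
\end{align*}
where $B_j=u(\psi_j)\cos^2\alpha_j+(H'^2-h'^2)(\psi_j)\sin^2\alpha_j$. Since $H=\sqrt{h^2+u}\ge b/2$, we have $B_j=O(\eta)$. Subtracting the two lines and summing gives
\begin{equation}\label{eq:exact}
\sum_ju'(\psi_j)\sin2\alpha_j=0 .
\end{equation}
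We also get $\sum_j|I_j-I_{j-1}|\le2\eta\sum_j\alpha_j=2\pi\eta$, and therefore
\begin{equation}\label{eq:osc}
|Y_i^2-Y_j^2|\le C\eta\qquad\text{for all }i,j .
\end{equation}

\emph{Position of the vertices.} Put $d_j=\alpha_j-\delta_q(\psi_j)$. Apply $\Theta_q$ to the equality $\psi_j+\alpha_j=\psi_{j+1}-\alpha_{j+1}$. Lemma \ref{lem:angle} and the mean value theorem give
\begin{equation}\label{eq:step}
\theta_q(\psi_{j+1})-\theta_q(\psi_j)-\frac{2\pi}q=c_jd_j+c_j'd_{j+1},
\qquad 0<c_j,c_j'\le C .
\end{equation}
The left sides add up to zero, so the $d_j$ are neither all positive nor all negative. As $d_j$ has the sign of $Y_j-J_q$, the number $J_q$ lies between $\min Y_j$ and $\max Y_j$. By \eqref{eq:osc} and \eqref{eq:asymp},
\[
|Y_j-J_q|\le C\eta/J_q\le Cq\eta .
\]
Since $\alpha_j\in(0,\pi/2)$ and $\delta_q$ stays away from $\pi/2$, we have $|d_j|\le C|\sin\alpha_j-\sin\delta_q(\psi_j)|$. Writing $s=\theta_q(\psi_0)$ and using \eqref{eq:step} again, we conclude that
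\begin{equation}\label{eq:close}
|d_j|\le Cq\eta,\qquad
\Big|\theta_q(\psi_j)-s-\frac{2\pi j}q\Big|\le Cq^2\eta\qquad(0\le j<q).
\end{equation}

\emph{Conclusion.} Define $v$ by $u=v\circ\theta_q$. By \eqref{eq:dtheta}, $u'\sin2\delta_q=2\kappa_qJ_q\,v'\circ\theta_q$. Replacing each $\alpha_j$ by $\delta_q(\psi_j)$ changes the sum \eqref{eq:exact} by $O(q^2\eta^2)$. Dividing by $2\kappa_qJ_q$, we find $\sum_jv'(\theta_q(\psi_j))=O(q^3\eta^2)$. Then \eqref{eq:close} yields
\[
\Big|\sum_jv'\Big(s+\frac{2\pi j}q\Big)\Big|\le Cq^3\eta\,\|u\|_{C^2}.
\]
This holds for every $s$, because $\psi_0$ was arbitrary. The integral of the sum against $\ee^{-ilqs}\,ds$ equals $ilq^2\int v(s)\,\ee^{-ilqs}\,ds$, and the claim follows.
\end{proof}

\section{Elliptic motions}\label{sec:motions}

Changing the axes of $\E_{a,b}$ adds a quadratic form in $\nn$ to $h^2$. A translation adds a linear form in $\nn$ to $h$. The resulting first variations of $h^2$, which we call \emph{elliptic motions} after \cite{KS}, span the space
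\[
\V=\operatorname{span}_{\C}\{1,\ \cos2\psi,\ \sin2\psi,\ h\cos\psi,\ h\sin\psi\}.
\]
We eliminate them by means of the conditions
\begin{equation}\label{eq:gauge}
\int f\,\ee^{-ij\psi}\,d\psi=0\qquad\text{for }|j|\le2 .
\end{equation}

\begin{lemma}\label{lem:transverse}
If $f\in\V$ satisfies \eqref{eq:gauge}, then $f=0$.
\end{lemma}

\begin{proof}
Write $f=f_0+hf_1$, with $f_0$ in the span of $1,\cos2\psi,\sin2\psi$ and $f_1$ in that of $\cos\psi,\sin\psi$. The shift $\psi\mapsto\psi+\pi$ preserves $f_0$ and $h$ and changes the sign of $f_1$. Hence
$0=\int f\,(\overline{f_0+f_1})\,d\psi=\int(|f_0|^2+h|f_1|^2)\,d\psi$.
\end{proof}

\begin{lemma}\label{lem:normalize}
Let $\Omega_n$ be convex domains whose support functions $H_n$ are bounded in $C^7$ and converge uniformly to the support function $h$ of $\E_{a,b}$. For large $n$, after a rigid motion of each $\Omega_n$, there are ellipses $\E_{a_n,b_n}$ with support functions $h_n$ such that $(a_n,b_n)\to(a,b)$ and the functions $u_n=H_n^2-h_n^2$ satisfy \eqref{eq:gauge}, are bounded in $C^7$ and tend uniformly to zero.
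\end{lemma}

\begin{proof}
The function $z\mapsto\int|H_n-z\cdot\nn|^3\,d\psi$ on $\R^2$ is strictly convex and tends to infinity with $|z|$, uniformly in $n$. Let $z_n$ be its minimum point. With $h$ in place of $H_n$ this function is even, so its minimum point is $0$. Hence $z_n\to0$. Move the origin to $z_n$. We still have $H_n\to h$, so $H_n>0$ for large $n$, and minimality gives $\int H_n^2\,\nn\,d\psi=0$.

The Fourier series of $H_n^2$ in $\psi$, truncated at degree two, now contains only the harmonics $0,\pm2$. It is therefore a quadratic form in $\nn$, and it converges to $h^2$. Call it $h_n^2$ and call its eigenvalues $a_n^2\ge b_n^2$. A rotation brings the corresponding ellipse to the position $\E_{a_n,b_n}$. This only translates $\psi$, which does not affect the stated properties of $u_n$.
\end{proof}

\section{Analytic extensions and linear rigidity}\label{sec:linear}

\begin{proposition}\label{prop:linear}
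Let $f$ be a distribution on $\E_{a,b}$ with $\|f\|_*<\infty$. If $f$ is $q$-balanced for every $q\ge3$, then $f\in\V$.
\end{proposition}

The case $e=0$ was settled in Section \ref{sec:outline}, so we assume $e>0$. Then the moduli $k_q$ are distinct and larger than $e$, and $\Sigma_e\subset\Sigma_{k_q}$. Throughout this section $f$ is as in the proposition, and constants may depend on it.

\subsection{Long orbits: extension up to the slits}

\begin{lemma}\label{lem:extension}
The distribution $f$ is the restriction of a holomorphic function on $X\setminus\Sigma_e$, and $|f|\le C\dist(\,\cdot\,,\Sigma_e)^{-N}$ there for some $N$.
\end{lemma}

\begin{proof}
We use only that $\|f\|_*<\infty$ and $L_q(f)=0$ for large $|q|$. Let $\sigma$ and $\sigma_q$ be the values of $\pi K'/(2K)$ for the moduli $e$ and $k_{|q|}$. By (E2), $\theta$ extends to a conformal map of $X\setminus\Sigma_e$ onto the cylinder $\{|\im\theta|<\sigma\}/2\pi\Z$. Likewise $\theta_q$ maps the smaller domain $X\setminus\Sigma_{k_{|q|}}$ onto the cylinder of half-width $\sigma_q$. Put
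\[
w_j=j\sinh(2j\sigma),\qquad \tilde w_q=q\sinh(2q\sigma_q).
\]
By \eqref{eq:asymp}, $\sigma_q=\sigma+O(q^{-2})$, so $w_q/\tilde w_q=1+O(1/|q|)$.

Let $g$ be a trigonometric polynomial in $\theta$. Its Dirichlet integral $\iint|g'|^2$ over $X\setminus\Sigma_e$ equals $2\pi\sum_jw_j|\hat g(j)|^2$. The Dirichlet integral is conformally invariant, so over the smaller domain we may compute it in the coordinate $\theta_q$. Keeping only the $q$-th term there, we obtain
\[
\tilde w_q\,|L_q(g)|^2\le\sum_jw_j|\hat g(j)|^2 .
\]
Take $\hat g(j)=\overline{A_{qj}}/w_j$ on an arbitrary finite set of indices $j\ne0$, and $\hat g(j)=0$ elsewhere. This gives $\sum_{j\ne0}|A_{qj}|^2/w_j\le1/\tilde w_q$. By Lemma \ref{lem:modes}, the term $j=q$ nearly exhausts this bound:
\begin{equation}\label{eq:area}
\sum_{j\ne0,q}\frac{|A_{qj}|^2}{w_j}\le\frac1{\tilde w_q}-\frac{|A_{qq}|^2}{w_q}\le\frac C{|q|\,w_q}.
\end{equation}

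Now let
\[
D_n=\sum_{|j|\le n}w_j|\hat f(j)|^2,\qquad T_n=\sup_{|j|\ge n}|\hat f(j)|<\infty .
\]
For $n$ large and $|q|\ge n$, consider the equation $\sum_jA_{qj}\hat f(j)=0$, in which $A_{q0}=0$. Estimate the terms with $0<|j|<n$ by Cauchy--Schwarz and \eqref{eq:area}, and those with $|j|\ge n$ by Lemma \ref{lem:modes}. Since $|q|w_q\ge nw_n$, we get
\[
|\hat f(q)|\le\Big(\frac{CD_{n-1}}{nw_n}\Big)^{1/2}+\frac12T_n .
\]
Taking the supremum over $|q|\ge n$ gives $w_nT_n^2\le CD_{n-1}/n$. Hence
\[
D_n\le D_{n-1}+2w_nT_n^2\le(1+C/n)D_{n-1},
\]
so $D_n$ grows at most polynomially. Thus $|\hat f(j)|\le C(1+|j|)^{N-1}\ee^{-\sigma|j|}$ for some $N\ge1$. The Fourier series of $f$ therefore converges for $|\im\theta|<\sigma$, and its sum is bounded by $C(\sigma-|\im\theta|)^{-N}$.

Finally, $\Pi_e$ is doubly periodic, hence Lipschitz, and it maps the edges of the cylinder into $\Sigma_e$. So $\dist(\,\cdot\,,\Sigma_e)\le C(\sigma-|\im\theta|)$.
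\end{proof}

\begin{remark}
The domain $X\setminus\Sigma_e$ contains the strip $|\im\f|<\operatorname{arcosh}(1/e)$. So every $L^2$ function orthogonal to all high modes is holomorphic in that whole strip, and this applies to the functions $v_j$ in Appendix~D of the arXiv version of \cite{KS}. We have not been able to reconcile this with the narrower strips assigned to them there. Nothing in the present paper relies on that appendix, and we make no claim about the basis property.
\end{remark}

\subsection{Triangles: crossing the slits}
Fix $q\ge3$. Let $K,K',\Lambda$ and $\sn$ refer to the modulus $k=k_q$, and put
\[
\tau=4K/q,\qquad G=f\circ\Pi_k .
\]
By \eqref{eq:Jq}, (E3) and the definition of $k_q$,
\[
k^2\sn^2(K-\tau/2)=\frac{k^2(1-a^2J_q^2)}{1-k^2a^2J_q^2}
=\frac{e^2(1-a^2J_q^2)}{1-b^2J_q^2-e^2a^2J_q^2}=e^2 .
\]
For real $s$ we have $|\sn(s+iK')|\ge1/e$ exactly when $|\sn s|\le e/k$. Hence, by (E2), $G$ is holomorphic outside the union of segments
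\begin{equation}\label{eq:segments}
S=\Pi_k^{-1}(\Sigma_e)=iK'+\big[-K+\tfrac\tau2,\ K-\tfrac\tau2\big]+\Lambda .
\end{equation}
Since $f$ is $q$-balanced, there is a constant $c$ such that
\begin{equation}\label{eq:trace}
\sum_{j=0}^{q-1}G(t+j\tau)=c
\end{equation}
for real $t$, and hence for $|\im t|<K'$. The symmetry $G(2K+2iK'-t)=G(t)$ and the periods $4K=q\tau$ and $4iK'$ extend \eqref{eq:trace}, \emph{with the same constant}, to all $t$ with $\im t\notin K'+2K'\Z$.

\begin{lemma}\label{lem:triangles}
The function $f$ extends holomorphically to all of $X$ except the four endpoints of the slits $\Sigma_e$.
\end{lemma}

\begin{proof}
Take $q=3$. Modulo $2K$, the real parts of points of $S$ fill $[-K/3,K/3]$, and $\tau\equiv-2K/3$. Let $t_1$ be an interior point of a segment of $S$. Modulo $2K$, the real parts of $t_1+\tau$ and $t_1-\tau$ lie in $(-K,-K/3)$ and $(K/3,K)$, so neither point belongs to $S$. Therefore
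\[
c-G(t+\tau)-G(t-\tau)
\]
is holomorphic near $t_1$. By \eqref{eq:trace} it agrees with $G$ on both sides of the segment. As $\Pi_k$ is locally biholomorphic at $t_1$, the function $f$ extends holomorphically to a neighborhood of $\Pi_k(t_1)$. Every interior point of the slits, including the two points at infinity, is of this form.
\end{proof}

\subsection{Pentagons: the order of the poles}

\begin{lemma}\label{lem:pentagons}
At each endpoint of $\Sigma_e$ the function $f$ has at most a simple pole.
\end{lemma}

\begin{proof}
Fix an endpoint, with abscissa $x_0=\pm1/e$, and let $q$ be odd. By (E1) and \eqref{eq:segments}, the endpoint is $\Pi_k(t_0)$ for some $t_0\in K+iK'-\tau/2+\Lambda$. By Lemma \ref{lem:triangles}, $G$ is holomorphic outside $\{t_0,t_0+\tau\}+\Lambda$. Since $q$ is odd, $j\tau\in\Lambda$ only if $q$ divides $j$. So only the terms $j=0,1$ of \eqref{eq:trace} can be singular at $t_0$. Moreover $G$ is even about $t_0+\tau/2$, that is, $G(t_0+\tau+s)=G(t_0-s)$. Consequently
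\begin{equation}\label{eq:odd}
G(t_0+s)+G(t_0-s)\quad\text{is holomorphic at }s=0 .
\end{equation}

Near $t_0$ the map $\Pi_k$ is biholomorphic, and $S$ coincides with $\{t_0+s:s\le0\}$. So Lemma \ref{lem:extension} gives $|G(t_0+s)|\le C|s|^{-N}$ for small $s\ne0$ with $\re s\ge0$. By \eqref{eq:odd} the same holds for $\re s\le0$. The singularity is thus at worst a pole.

Suppose that its order is $m\ge2$. By \eqref{eq:odd} the principal part of $G(t_0+s)$ is odd. Hence $m$ is odd, $m\ge3$, and the coefficient of $s^{1-m}$ vanishes. In the local coordinate $\zeta=x-x_0$ on $X$, write
\[
f=\beta_0\zeta^{-m}(1+\beta\zeta+\cdots),\qquad\beta_0\ne0 .
\]
The numbers $m$ and $\beta$ do not depend on $q$. By (E3), $\zeta=\sn(t_0+s)-x_0=x_1s+x_2s^2+\cdots$, with $x_1^2=R_k(x_0)\ne0$ and $x_2=R_k'(x_0)/4$. Thus
\[
G(t_0+s)=\beta_0(x_1s)^{-m}\big(1+(\beta x_1-mx_2/x_1)s+\cdots\big),
\]
and the vanishing of the second coefficient reads
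\[
\beta=\frac m4\,\frac{R_k'(x_0)}{R_k(x_0)}
=-\frac{mx_0}2\Big(\frac1{1-x_0^2}+\frac{k^2}{1-k^2x_0^2}\Big).
\]
The right side is an injective function of $k^2$. It cannot equal $\beta$ for both $k=k_3$ and $k=k_5$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:linear}]
By Lemmas \ref{lem:triangles} and \ref{lem:pentagons}, $(1-e^2x^2)f$ is holomorphic on $X$ except for poles of order at most two at the points at infinity. It is therefore a Laurent polynomial in $y+ix=\ee^{i\f}$ with exponents between $-2$ and $2$. In other words, it is a linear combination of $x^2,xy,y^2,x,y$. By \eqref{eq:phi}, $f$ is a linear combination of $\sin^2\psi$, $\sin\psi\cos\psi$, $\cos^2\psi$, $h\sin\psi$ and $h\cos\psi$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

We may assume that $r=7$ and $\E_0=\E_{a,b}$. Suppose that the theorem fails. Then there are rationally integrable domains $\Omega_n$, none of them an ellipse, whose boundary parametrizations are bounded in $C^7$ and converge to $\gamma_0$ in $C^1$. By interpolation they converge in $C^2$, so for large $n$ the curvatures have a positive lower bound. The boundary points $P_n(\psi)$, as functions of the normal angle, are then bounded in $C^6$. Since $H_n'=P_n\cdot\nn'$, the support functions $H_n$ are bounded in $C^7$. They converge uniformly to $h$.

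Let $u_n\ne0$ be given by Lemma \ref{lem:normalize}. In expressions involving the index $n$, the objects $\theta$, $\theta_q$, $L_q$ and $\|\cdot\|_*$ are those of $\E_{a_n,b_n}$. Put
\[
\nu_n=\|u_n\|_*\to0,\qquad N_n=\nu_n^{-1/7}\to\infty,\qquad f_n=u_n/\nu_n .
\]
The $C^7$ bound gives $|\hat u_n(j)|\le\min\{\nu_n,C|j|^{-7}\}$. Splitting the Fourier series at $|j|=N_n$, we get
\[
\|u_n\|_{C^1}\le C\nu_nN_n^2,\qquad \|u_n\|_{C^2}\le C\nu_nN_n^3 .
\]
So Proposition \ref{prop:preservation} applies for large $n$ and yields
\begin{equation}\label{eq:almost}
\Big|\int f_n\,\ee^{-ilq\theta_q}\,d\theta_q\Big|\le Cq\,\nu_nN_n^5=\frac{Cq}{N_n^2}
\qquad(q\ge3,\ l\ne0).
\end{equation}

Since $f_n$ is real and its Fourier coefficients tend to zero, $|\hat f_n(j_n)|=1$ for some $j_n\ge0$. The $C^7$ bound forces $j_n\le CN_n$. If $j_n\ge3$, then Lemma \ref{lem:modes} and \eqref{eq:almost} give
\[
1\le|L_{j_n}(f_n)|+\frac C{j_n}\le\frac C{N_n}+\frac C{j_n}.
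\]
Hence the sequence $j_n$ is bounded. Pass to a subsequence along which $j_n$ is constant and $\hat f_n(j)$ converges for each $j$. The limits are the Fourier coefficients of a distribution $f$ on $\E_0$, and $\|f\|_*=1$.

If $\chi_n\to\chi$ in $C^1$, then $\int f_n\chi_n\,d\psi\to\int f\chi\,d\psi$. Indeed, written in the respective Lazutkin angles, the densities $\chi_n\,d\psi/d\theta$ converge in $C^1$. So their Fourier coefficients converge in $\ell^1$, while those of $f_n$ are bounded by $1$ and converge termwise.

We may therefore let $n\to\infty$ in \eqref{eq:gauge} and, for fixed $q$ and $l$, in \eqref{eq:almost}; recall that $J_q$ is continuous in $(a,b)$. Thus $f$ satisfies \eqref{eq:gauge} and is $q$-balanced for every $q\ge3$. Proposition \ref{prop:linear} gives $f\in\V$, and Lemma \ref{lem:transverse} gives $f=0$. This contradicts $\|f\|_*=1$. \qed

\begin{remark}\label{rem:fewer}
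Let $e_0>0$ and fix any $q_0\ge4$. Lemma \ref{lem:extension} and the bound on $j_n$ involve only large $q$. Lemma \ref{lem:triangles} adds only $q=3$, and in Lemma \ref{lem:pentagons} any odd $q\ge q_0$ can take the place of $5$. So the Main Theorem remains true, with $\varepsilon$ depending also on $q_0$, if rational integrability is weakened to $(R_q)$ for $q=3$ and for all $q\ge q_0$.
\end{remark}

\end{document}
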